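\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\height}{height}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Min}{Min}
\newcommand{\nn}{\mathfrak n}
\newcommand{\jj}{\mathfrak j}
\newcommand{\ii}{\mathfrak i}
\newcommand{\qq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Lt}{\otimes^{\mathbf L}}

\begin{document}

\title{Koszul complexes, codimension and Golod rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

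\begin{abstract}
Let $R=S/I$, where $S$ is a regular local ring, or a polynomial ring and $I$ is graded. We prove that the Lusternik--Schnirelmann category of the Koszul complex of $R$ is at most the height of $I$. The classical bound is the projective dimension of $R$, and category at most one forces $R$ to be Golod. It follows that every product of more than $\height I$ Koszul homology classes of positive degree vanishes, and that the regularity of a Koszul algebra never exceeds its codimension. In prime characteristic the same method bounds the category by an $F$-threshold. This shows that the $k$th symbolic power of an arbitrary ideal is Golod as soon as $k\geq 2$ is at least the height of each of its minimal primes.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(S,\nn,K)$ be a regular local ring of dimension $n$ and of arbitrary characteristic, or a standard graded polynomial ring in $n$ variables over a field $K$ with graded maximal ideal $\nn$. Let $I$ be a proper ideal, graded in the second case, and put $R=S/I$. We write $\Omega$ for the Koszul complex of $S$ on a minimal set of generators of $\nn$. The homology of the DG algebra $\Omega\otimes_SR$ is $\Tor^S(R,K)$. For $I\subset\nn^2$ the Poincar\'e series of $K$ over $R$ and of $R$ over $S$ satisfy Serre's coefficientwise inequality
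\[
P^R_K(t)\leq \frac{(1+t)^n}{1-t(P^S_R(t)-1)},
\]
and $R$, or $I$, is \emph{Golod} when the two sides agree. By Golod's theorem this happens exactly when all products and Massey products of Koszul homology classes of positive degree are trivial.

A standard way of proving that an ideal is Golod is to find Koszul cycles which multiply to zero. Herzog and Huneke \cite{HH} did this with Jacobians, and proved that proper ordinary and symbolic powers of graded ideals are Golod in characteristic zero. Herzog and Ahangari Maleki \cite{HM} gave a description of the cycles that is valid over any field. Together with a criterion from \cite{AM}, it yields the same conclusions for monomial ideals in all characteristics. On the other hand, a product of two ideals need not be Golod \cite{DS}, although it is so in dimension three \cite{LV}.

This paper addresses the question behind these results: for an arbitrary ideal, what limits the multiplication on the Koszul complex? We measure the multiplication by the module version of the Lusternik--Schnirelmann category, due to Halperin and Lemaire \cite{HL}, and denote the resulting integer by $\cat(I)$. It bounds the length of nonzero products and also takes Massey products into account. In particular $\cat(I)\leq 1$ implies that $R$ is Golod. For degree reasons $\cat(I)\leq\pd_SR$, and this is the usual estimate in the homotopy theory of local rings, see \cite{AH}. Our main result, Theorem~\ref{main}, is the inequality
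\[
\cat(I)\leq\height I .
\]
Nothing is assumed about the depth, the associated primes or the singularities of $R$. Thus a single component of small codimension controls the multiplication along the whole resolution, however long the resolution may be.

For Cohen--Macaulay rings this is the classical estimate, and for height one it is Shamash's theorem \cite{Sh} that such ideals are Golod. The closest earlier result that we know is due to Bruns \cite{Br}: in equal characteristic, a product of more than $\height I$ classes \emph{of homological degree one} is zero. Our theorem gives this for classes of all positive degrees. As in Bruns' work, the height enters through big Cohen--Macaulay objects. They were used to study tensor powers of morphisms of complexes by Avramov, Iyengar and Neeman \cite{AIN}.

In Section~1 we recall the category and prove a base change principle for it, Proposition~\ref{change}. In Section~2 we apply this principle twice. A big Cohen--Macaulay algebra over one component of $R$ gives the main theorem. In prime characteristic, the perfect closure of $S$ gives a second bound, by the $F$-threshold of $I$, and with it a Golod criterion, see Theorem~\ref{threshold}.

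Section~3 contains the applications. The principal one, Theorem~\ref{koszul}, says that every Koszul algebra $R=S/I$ satisfies
\[
\reg_SR\leq\height I .
\]
Avramov, Conca and Iyengar \cite{ACI} proved that $\reg_SR\leq\pd_SR$, and asked whether $\pd_SR$ is at most the number $g$ of defining quadrics. We do not answer that question, but its consequence $\reg_SR\leq g$ now follows from $\height I\leq g$. The bound by the height was known for Cohen--Macaulay Koszul algebras by \cite{ACI}, and for algebras with a quadratic Gr\"obner basis by reduction to edge ideals \cite{HVT}. Its analogue for smooth complex varieties cut out by quadrics is contained in \cite{BEL}. For arbitrary ideals generated by quadrics it fails badly \cite{Koh}.

Finally we return to the problem studied in \cite{HM}. Theorem~\ref{symbolic} shows that in prime characteristic the symbolic power $J^{(k)}$ of an arbitrary ideal $J$ is Golod, provided that $k\geq2$ is at least the height of each minimal prime of $J$. The Artin--Rees argument which treats large ordinary powers \cite{HWY} is not available here, since symbolic Rees algebras need not be Noetherian. We do not claim that this exponent is optimal, and this last application, unlike the main theorem, is not proved for local rings of characteristic zero.

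\section{The category of the Koszul complex}

All DG algebras are graded-commutative and concentrated in non-negative homological degrees. Our reference for them is \cite{Av}. Let $T$ be a DG algebra and $J\subset T$ a DG ideal. We write $J^{\otimes r}$ for the $r$-fold derived tensor product of $J$ over $T$, with $J^{\otimes 0}=T$, and
\[
\mu^r_J\colon J^{\otimes r}\longrightarrow T
\]
for the morphism in the derived category $D(T)$ induced by the inclusion. If $U\to J$ is a semifree resolution, then $\mu_J^r$ is represented by the map $U\otimes_T\cdots\otimes_TU\to T$. As the source of this map is semifree, $\mu^r_J$ vanishes if and only if the map is null-homotopic.

\begin{Lemma}\label{null}
One has $\mu^r_J=0$ in each of the following cases:
\begin{enumerate}
\item[(a)] $J_0=0$, and $H_i(T)=0$ for $i\geq r$;
\item[(b)] $H_i(T)=0$ for $i>0$, and the image of $J_0$ in $H_0(T)$ is an ideal whose $r$th power is zero.
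\end{enumerate}
\end{Lemma}

\begin{proof}
(a) We may choose $U$ in degrees $\geq1$, so that its $r$th tensor power lives in degrees $\geq r$. The map representing $\mu^r_J$ therefore becomes zero when composed with the quasi-isomorphism $T\to T/(T_{\geq r}+\partial T_r)$.

(b) Choose $U$ in degrees $\geq 0$ and compose with the quasi-isomorphism $T\to H_0(T)$. The composite is concentrated in degree zero, where its image lies in the $r$th power of the image of $J_0$.
\end{proof}

Let $A$ be a DG algebra such that $H_0(A)$ is a field, and let $\bar A$ be the kernel of $A\to H_0(A)$. The \emph{category} of $A$ is
\[
\cat A=\inf\{m\geq0 : \mu^{m+1}_{\bar A}=0\}.
\]
Equivalently, $A$ splits off from the cone of $\mu^{m+1}_{\bar A}$ in $D(A)$. This is the module category of \cite{HL} in the language of derived categories. A quasi-isomorphism of DG algebras induces an equivalence of derived categories that preserves tensor products and the morphism $\bar A\to A$, and so it preserves the category. We set
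\[
\cat(I)=\cat(\Omega\otimes_SR).
\]

It is convenient to use another model. Fix a Tate resolution $X\to R$. This is a DG $S$-algebra resolution with $X_0=S$ and all $X_i$ finite free, and we take it graded in the graded case. From now on
\[
A=X\otimes_SK .
\]
The maps $A\leftarrow X\otimes_S\Omega\to R\otimes_S\Omega$ are quasi-isomorphisms of DG algebras, so $\cat(I)=\cat A$. We have $A_0=K$, $\bar A=A_{\geq1}$ and $H(A)=\Tor^S(R,K)$, and Lemma~\ref{null}(a) gives $\cat(I)\leq\pd_SR$. The algebra $A$ does not change when $S$ is localized at $\nn$ or completed.

Put $W=\bar A\Lt_AK$ and $w(t)=\sum_i\dim_KH_i(W)\,t^i$. The exact sequence $0\to\bar A\to A\to K\to0$ shows that
\begin{equation}\label{W}
H_i(W)=\Tor^A_{i+1}(K,K)\quad\text{for } i\geq1,\qquad H_i(W)=0\quad\text{for } i\leq0 .
\end{equation}
Suppose that $I\subset\nn^2$. The acyclic closure of $K$ over $R$ is a minimal $R$-free resolution \cite[Theorem~6.3.5]{Av}, and it is semifree over its subalgebra $\Omega\otimes_SR$. This gives the well-known isomorphism of vector spaces
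\begin{equation}\label{factor}
\Tor^R(K,K)\cong\textstyle\bigwedge K^n\otimes_K\Tor^A(K,K),
\end{equation}
which preserves internal degrees in the graded case. In particular
\begin{equation}\label{series}
P^R_K(t)=(1+t)^n(1+t\,w(t)).
\end{equation}

The next proposition collects the standard consequences of a bound on the category. We include the short proofs.

\begin{Proposition}\label{consequences}
Suppose that $\cat(I)\leq m$.
\begin{enumerate}
\item[(a)] Every product of $m+1$ elements of $H_{\geq1}(\Omega\otimes_SR)$ is zero.
\item[(b)] There is a filtration $\Tor^S(R,K)=F^0\supset F^1\supset\cdots\supset F^{m+1}=0$ such that $F^j/F^{j+1}$ is a subquotient of the $j$th tensor power of $H(W)$ over $K$. Homological degrees, and internal degrees in the graded case, are respected.
\item[(c)] If $m=1$ and $I\subset\nn^2$, then $R$ is Golod.
\end{enumerate}
\end{Proposition}

\begin{proof}
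Let $F^j$ be the image of $H(\bar A^{\otimes j})\to H(A)$. In the graded case we compute the tensor powers with graded resolutions, which remain semifree when the internal grading is forgotten. By assumption $F^{m+1}=0$. A product of $m+1$ classes of positive degree lies in $F^{m+1}$, and (a) follows.

(b) Tensoring $\bar A\to A\to K$ with $\bar A^{\otimes j}$ gives an exact triangle
\[
\bar A^{\otimes(j+1)}\longrightarrow\bar A^{\otimes j}\longrightarrow\bar A^{\otimes j}\Lt_AK\cong W\otimes_K\cdots\otimes_KW,
\]
with $j$ factors on the right. The cokernel of the first map in homology surjects onto $F^j/F^{j+1}$ and embeds into the homology of the third term.

(c) Since $H(\bar A)\to H(A)$ is injective and $F^2=0$, the triangle for $j=1$ shows that $\bar A\to W$ is injective in homology. Now $W$ is a complex of vector spaces on which $A$ acts through $K$. Regard $H(\bar A)$ as such a complex, with zero differential, and choose a chain map $W\to H(\bar A)$ which induces a left inverse in homology. The composite $\bar A\to H(\bar A)$ is an isomorphism in $D(A)$. Hence $W\cong H(\bar A)\otimes_K(K\Lt_AK)$, that is,
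\[
w(t)=(P^S_R(t)-1)(1+t\,w(t)).
\]
By (\ref{series}) this is equality in Serre's inequality.
\end{proof}

Both of our bounds rest on the following principle. It allows us to test the vanishing of $\mu^{m+1}_{\bar A}$ over a large $S$-algebra, before passing to a residue field.

\begin{Proposition}\label{change}
Let $B$ be an $S$-algebra, $\jj\subset B$ an ideal containing $IB$, and $B\to L$ a homomorphism to a field whose kernel contains $\nn B+\jj$. Set $T=X\otimes_SB$, and let $J=\jj\oplus T_{\geq1}$ be the kernel of the map of DG algebras $T\to B/\jj$. Suppose that
\begin{enumerate}
\item[(i)] $\Tor^B_i(B/\jj,L)=0$ for all $i>0$, and
\item[(ii)] $\mu^{m+1}_J=0$ in $D(T)$.
\end{enumerate}
Then $\cat(I)\leq m$.
\end{Proposition}

\begin{proof}
Put $A'=T\otimes_BL=A\otimes_KL$, and choose a semifree resolution $U\to J$ over $T$. Then $U'=U\otimes_BL$ is semifree over $A'$, and the map $U'\to A'$ has its image in $\bar A'$. Since $T$ is a complex of free $B$-modules, so is $U$, and we may take it bounded below. Thus $U'$ computes $J\Lt_BL$, and there is an exact triangle
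\[
U'\longrightarrow A'\longrightarrow (B/\jj)\Lt_BL .
\]
By (i) the last term is $L$. Hence $U'\to\bar A'$ is a semifree resolution.

By (ii) the map $U^{\otimes_T(m+1)}\to T$ has a $T$-linear null-homotopy. Applying $-\otimes_BL$ we obtain an $A'$-linear null-homotopy of $U'^{\,\otimes_{A'}(m+1)}\to A'$. Therefore $\mu^{m+1}_{\bar A'}=0$.

It remains to descend from $L$ to $K$. Let $V\to\bar A$ be a semifree resolution over $A$. Then $V\otimes_KL$ is a semifree resolution of $\bar A'$, so the map
\[
V^{\otimes_A(m+1)}\otimes_KL\longrightarrow A\otimes_KL
\]
is null-homotopic. Restrict a null-homotopy to $V^{\otimes_A(m+1)}$ and compose it with the $A$-linear map $A\otimes_KL\to A$ given by a $K$-linear retraction of $K\subset L$. The result is a null-homotopy of $V^{\otimes_A(m+1)}\to A$.
\end{proof}

\section{Two bounds and a Golod criterion}

We will use the following theorem of Hochster and Huneke \cite{HoHu92,HoHu95} in equal characteristic and of Andr\'e \cite{An} in mixed characteristic. For the passage to all systems of parameters see \cite[Corollary~8.5.3]{BH}.

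\begin{Theorem}\label{big}
Every complete Noetherian local domain $(D,\mathfrak m)$ has a balanced big Cohen--Macaulay algebra, that is, a $D$-algebra $B$ with $\mathfrak mB\neq B$ on which every system of parameters of $D$ is a regular sequence.
\end{Theorem}

The next lemma is a standard property of such algebras.

\begin{Lemma}\label{flatdim}
Let $S$ be a complete regular local ring, $P$ a prime ideal of height $h$, and $B$ a balanced big Cohen--Macaulay algebra over $D=S/P$. Then $\Tor^S_i(N,B)=0$ for all $i>h$ and all finitely generated $S$-modules $N$.
\end{Lemma}

\begin{proof}
Let $s\leq n$ be the largest integer with $\Tor_s^S(N,B)\neq0$ for some finitely generated $N$. Using a prime filtration we may assume that $N=S/\qq$ with $\qq$ prime, say of height $r$. Choose a regular sequence $y=y_1,\ldots,y_r$ in $\qq$. Then $\qq$ is minimal over $(y)$, so $S/\qq$ embeds into $S/(y)$. By the choice of $s$, the module $\Tor_s^S(S/\qq,B)$ embeds into $\Tor_s^S(S/(y),B)$, which is the Koszul homology $H_s(y;B)$. So $H_s(y;B)\neq0$, and if $r\leq h$ we are done.

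Suppose that $r>h$. We have
\[
\dim D/(y)D\leq n-r=\dim D-(r-h).
\]
By prime avoidance, $(y)D$ contains $r-h$ elements which are part of a system of parameters of $D$. They form a regular sequence on $B$. By depth sensitivity \cite[Theorem~1.6.16]{BH}, which holds for arbitrary modules, $H_i(y;B)=0$ for $i>r-(r-h)=h$. Hence $s\leq h$.
\end{proof}

We can now prove the main result.

\begin{Theorem}\label{main}
For every proper ideal $I$ of $S$ one has $\cat(I)\leq\height I$.
\end{Theorem}

\begin{proof}
Localizing at $\nn$ and completing change neither side, so we may assume that $S$ is complete. Let $h=\height I$, choose a prime $P\supset I$ of height $h$, and let $B$ be a balanced big Cohen--Macaulay algebra over $S/P$. Let $L$ be the quotient of $B$ by a maximal ideal containing $\nn B$.

Since $IB=0$, we may apply Proposition~\ref{change} with $\jj=0$. Condition (i) is then trivially satisfied, and $J=T_{\geq1}$. By Lemma~\ref{flatdim},
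\[
H_i(T)=\Tor^S_i(R,B)=0\quad\text{for } i\geq h+1 .
\]
So Lemma~\ref{null}(a) gives $\mu_J^{h+1}=0$, which is condition (ii) with $m=h$.
\end{proof}

The filtration of $T$ by homological degree is not the filtration of $A$ by homological degree. The modules $H_j(T)$ are in general far from flat over $B$, and each of them can contribute to $H_i(A\otimes_KL)$ for many $i\geq j$. This is how $h+1$ layers account for a resolution of arbitrary length.

\medskip
For the second bound, assume that $S$ has prime characteristic $p$, and let $q$ range over the powers of $p$. We write $I^{[q]}$ for the ideal generated by the $q$th powers of the elements of $I$. The \emph{$F$-threshold} of $I$ with respect to itself \cite{MTW} is
\[
c(I)=\limsup_{q\to\infty}\frac{\nu(q)}{q},\qquad\text{where}\quad \nu(q)=\max\{r: I^r\not\subset I^{[q]}\}.
\]
It is at most the number of generators of $I$. We need two facts.
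\begin{enumerate}
\item[(1)] The Frobenius endomorphism of $S$ is flat, by Kunz \cite{Ku}.
\item[(2)] If $B\to B'$ and $B\to B''$ are maps of perfect rings of characteristic $p$, then $\Tor_i^B(B',B'')=0$ for $i>0$, by Bhatt and Scholze \cite[Lemma~3.16]{BS}.
\end{enumerate}

The criterion of Ahangari Maleki \cite{AM} used in \cite{HM} asks for an ideal between $I$ and $\nn$ which carries the Koszul cycles and whose square lies in $I$. In the following proof such an ideal is found in the perfect closure of $S$.

\begin{Theorem}\label{threshold}
If $S$ has prime characteristic, then $\cat(I)\leq c(I)$. In particular, if $I\subset\nn^2$ and $c(I)<2$, then $I$ is Golod.
\end{Theorem}

\begin{proof}
We may assume that $S$ is local. Let $m=\lfloor c(I)\rfloor$, and choose a real number $0<\gamma<1$ with $(m+1)\gamma>c(I)$. Let $B=\bigcup_qS^{1/q}$ be the perfect closure of $S$. It is local, with maximal ideal $\mathfrak M$ and perfect residue field $L$, and by (1) it is flat over $S$. For $a\in\mathbb Z[1/p]$ with $a\geq0$ put
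\[
\ii_a=\{b\in B: b^q\in I^{aq}\ \text{for all } q\gg0\},\qquad\text{and let}\quad \jj=\bigcup_{a>\gamma}\ii_a .
\]
The $\ii_a$ are ideals of $B$ which decrease as $a$ grows. They satisfy $\ii_0=B$ and $\ii_a\ii_{a'}\subset\ii_{a+a'}$, and $IB\subset\ii_1\subset\jj\subset\mathfrak M$. We check the two conditions of Proposition~\ref{change}.

(i) An element $b$ lies in $\ii_a$ if and only if $b^p$ lies in $\ii_{pa}$. Hence the $B$-algebra $\bigoplus_a\ii_at^a$ is perfect. By (2), $\Tor^B_i(\ii_a,L)=0$ for all $i>0$ and all $a$, and so $\Tor^B_i(\jj,L)=0$ for $i>0$.

Let $b\in\ii_a$ with $a>\gamma$. Choose $q$ so large that $a-1/q>\gamma$ and $b^q\in I^{aq}=I\cdot I^{aq-1}$. Taking $q$th roots we find that $b\in\mathfrak M\,\ii_{a-1/q}\subset\mathfrak M\jj$. Thus $\jj\otimes_BL=0$ as well. It follows that $\Tor^B_i(B/\jj,L)=0$ for $i>0$.

(ii) Since $B$ is flat over $S$, the homology of $T=X\otimes_SB$ is $B/IB$, concentrated in degree zero. By Lemma~\ref{null}(b) it suffices to show that $\jj^{m+1}\subset IB$. A product $b$ of $m+1$ elements of $\jj$ lies in $\ii_a$ for some $a>(m+1)\gamma>c(I)$. For large $q$ we have $aq>\nu(q)$, and therefore $b^q\in I^{aq}\subset I^{[q]}$. Taking $q$th roots gives $b\in IB$.

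Hence $\cat(I)\leq m$. The last assertion follows from Proposition~\ref{consequences}(c).
\end{proof}

\section{Applications}

Serre's inequality bounds the resolution of $K$ over $R$ in terms of the resolution of $R$ over $S$. Our first application contains an inequality in the opposite direction, whose shape depends only on the codimension. It follows at once from Theorem~\ref{main}, Proposition~\ref{consequences} and (\ref{series}).

\begin{Corollary}\label{reverse}
Let $h=\height I$.
\begin{enumerate}
\item[(a)] Every product of $h+1$ elements of positive degree in the algebra $\Tor^S(R,K)$ is zero.
\item[(b)] Suppose that $I\subset\nn^2$, and write $P^R_K(t)=(1+t)^n(1+t\,w(t))$. Then, coefficientwise,
\[
P^S_R(t)\leq1+w(t)+w(t)^2+\cdots+w(t)^h .
\]
\end{enumerate}
\end{Corollary}

In the graded case the same argument bounds the degrees of syzygies. We write $t_i^S(R)$ and $t^R_i(K)$ for the largest internal degrees in which $\Tor^S_i(R,K)$ and $\Tor^R_i(K,K)$ are nonzero. Recall that $\reg_SR=\max_i\{t_i^S(R)-i\}$, and that $R$ is a \emph{Koszul algebra} if $t_i^R(K)\leq i$ for all $i$.

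\begin{Theorem}\label{koszul}
Let $S$ be a polynomial ring over any field, and let $I\subset\nn^2$ be a graded ideal of height $h$. Let $\rho$ be a real number such that $t^R_{i+1}(K)\leq\rho i+1$ for all $i\geq1$. Then
\[
t_i^S(R)\leq\rho i+\min\{i,h\}\quad\text{for all } i .
\]
In particular, if $R$ is a Koszul algebra, then
\[
\reg_SR\leq h=\dim S-\dim R .
\]
\end{Theorem}

\begin{proof}
By (\ref{W}) and (\ref{factor}), the space $H_i(W)$ is zero for $i\leq0$, and for $i\geq1$ it lives in internal degrees at most $t^R_{i+1}(K)\leq\rho i+1$.

Let $i\geq1$, and suppose that $\Tor^S_i(R,K)$ is nonzero in internal degree $d$. By Theorem~\ref{main} and Proposition~\ref{consequences}(b), there are an integer $j\leq h$ and positive integers $i_1,\ldots,i_j$ with sum $i$ such that
\[
H_{i_1}(W)\otimes_K\cdots\otimes_KH_{i_j}(W)
\]
is nonzero in internal degree $d$. Then $j\leq i$, and
\[
d\leq\sum_{s=1}^j(\rho i_s+1)=\rho i+j .
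\]
This proves the first assertion. For a Koszul algebra we may take $\rho=1$.
\end{proof}

The following example shows that Theorems~\ref{main} and~\ref{koszul} are sharp in every codimension, even for rings that are very far from being Cohen--Macaulay.

\begin{Example}
Fix $h,d\geq1$, and let $S$ be the polynomial ring in variables $u_i$ and $x_{ij}$, where $1\leq i\leq h$ and $1\leq j\leq d$. The ideal $I$ generated by all $u_ix_{ij}$ has height $h$, and $R$ is Koszul because $I$ is generated by quadratic monomials \cite{Fr}. The algebra $R$ is a tensor product of $h$ algebras, each defined by an ideal with a linear resolution and each of projective dimension $d$. By the K\"unneth formula there is a nonzero product of $h$ Koszul homology classes of positive degree, and
\[
\cat(I)=\reg_SR=h,\qquad\text{whereas}\quad\pd_SR=hd .
\]
\end{Example}

We now turn to powers. The advantage of the $F$-threshold is that it can be estimated at the associated primes. The counting argument below is the one Hochster and Huneke use to compare symbolic and ordinary powers \cite{HoHu02}. A bar over an ideal denotes its integral closure.

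\begin{Proposition}\label{local}
Let $S$ have prime characteristic, and let $k\geq2$ and $\ell\geq1$. Suppose that for every $P\in\Ass(S/I)$ there is an ideal $\fa\subset S_P$ of analytic spread at most $\ell$ such that
\[
\fa^k\subset IS_P\subset\overline{\fa^k}.
\]
Then $\cat(I)\leq\lceil\ell/k\rceil$. If $k\geq\ell$, then $I$ is Golod.
\end{Proposition}

\begin{proof}
The map $S/I\to\bigoplus_{P\in\Ass(S/I)}(S/I)_P$ is injective, and it stays injective after base change along the Frobenius map, which is flat. So an inclusion $I^r\subset I^{[q]}$ can be checked in the rings $S_P$ with $P\in\Ass(S/I)$.

Fix such a prime, and let $S'$ be the localization of $S_P[z]$ at $PS_P[z]$. It is faithfully flat over $S_P$ and has an infinite residue field. Hence $\fa S'$ has a reduction $\fb=(g_1,\ldots,g_\ell)$. Then $\fb^k$ is a reduction of $IS'$, so there is an integer $r_0$ with
\[
I^rS'\subset\fb^{k(r-r_0)}\quad\text{for all } r\geq r_0 .
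\]
If $a_1+\cdots+a_\ell\geq(k+\ell-1)q$, then $\sum_i\lfloor a_i/q\rfloor>k-1$. Applied to monomials in the $g_i$, this shows that
\[
\fb^{(k+\ell-1)q}\subset(\fb^k)^{[q]}\subset I^{[q]}S' .
\]
Thus $I^rS_P\subset I^{[q]}S_P$ whenever $r\geq r_0+(k+\ell-1)q/k$. There are only finitely many associated primes, so $c(I)\leq(k+\ell-1)/k$. Theorem~\ref{threshold} now gives
\[
\cat(I)\leq\lfloor(k+\ell-1)/k\rfloor=\lceil\ell/k\rceil .
\]

Finally, $IS_P\subset\overline{P^kS_P}=P^kS_P$ for any $P\in\Ass(S/I)$. By the Zariski--Nagata theorem $I\subset P^{(k)}\subset\nn^2$, and the last assertion follows from Proposition~\ref{consequences}(c).
\end{proof}

For a proper ideal $J$, graded if $S$ is a polynomial ring, the symbolic and the saturated powers are
\[
J^{(k)}=\bigcap_{P\in\Min(S/J)}(J^kS_P\cap S)\qquad\text{and}\qquad\widetilde{J^k}=\bigcup_{t\geq1}(J^k:\nn^t).
\]

\begin{Theorem}\label{symbolic}
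Let $S$ have prime characteristic, let $J$ be a nonzero proper ideal, and let $k\geq2$.
\begin{enumerate}
\item[(a)] If all minimal primes of $J$ have height at most $b$, then $\cat(J^{(k)})\leq\lceil b/k\rceil$, and $J^{(k)}$ is Golod for $k\geq b$.
\item[(b)] If $\dim S/J>0$, then $\widetilde{J^k}$ is Golod for $k\geq n-1$.
\item[(c)] The ideal $\overline{J^k}$ is Golod whenever $k$ is at least the analytic spread of $J$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We may assume that $S$ is local, and we apply Proposition~\ref{local} with $\fa=JS_P$. The analytic spread of $JS_P$ is at most $\height P$, and also at most the analytic spread of $J$.

In (a) the associated primes of $J^{(k)}$ are the minimal primes of $J$, and at these primes $J^{(k)}$ agrees with $J^k$. In (b) the associated primes of $\widetilde{J^k}$ are different from $\nn$. So they have height at most $n-1$, and at these primes $\widetilde{J^k}$ agrees with $J^k$. In (c) we use that integral closure commutes with localization.
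\end{proof}

Together with the characteristic zero theorem of Herzog and Huneke \cite[Theorem~2.3]{HH}, this gives a statement that does not depend on the base field.

\begin{Corollary}
Let $J$ be a nonzero proper graded ideal in a polynomial ring over an arbitrary field, and suppose that its minimal primes have height at most $b$. Then $J^{(k)}$ is Golod for all $k\geq\max\{2,b\}$.
\end{Corollary}

\end{document}
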